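# The classification of metrically homogeneous graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected graph is *metrically homogeneous* if every isometry between finite subsets, in the path metric, extends to an automorphism. We prove Cherlin's conjecture that his catalogue of countable metrically homogeneous graphs is complete.

## 1. Introduction

Moss [Mo] and Cameron [Ca] asked for a classification of the countable metrically homogeneous graphs. Cherlin [Ch1, Ch2] conjectured the following answer.

Let 𝒜(δ,K₁,K₂,C₀,C₁) be the class of finite integer metric spaces of diameter at most δ in which every triangle, with perimeter P and shortest side m, satisfies

- P < C₀, if P is even;
- P < C₁ and 2K₁ < P < 2K₂+2m, if P is odd.

A *(1,δ)-space* is a metric space whose nonzero distances lie in {1,δ}. A graph of diameter δ is *antipodal* if each vertex has exactly one vertex at distance δ. The catalogue consists of:

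1. the connected homogeneous graphs, which have diameter at most 2;
2. the finite examples, classified by Cameron, and the regular trees of cliques T_{m,n};
3. the Fraïssé limits of the amalgamation classes obtained from some 𝒜(δ,K₁,K₂,C₀,C₁), with 3 ≤ δ ≤ ∞, by forbidding a set of (1,δ)-spaces;
4. antipodal graphs Γ^δ_{a,n} of diameter δ and clique number n−1, for finite δ,n ≥ 4.

**Theorem.** *Every countable metrically homogeneous graph is in the catalogue.*

**Previous results.** Lachlan and Woodrow [LW] settled diameter 2, and Amato, Cherlin and Macpherson [ACM] settled diameter 3. Cherlin classified the graphs of non-generic type [Ch1] and reduced infinite diameter to finite diameter [Ch2]. His draft on diameter 4 [Ch3] is marked as work in progress. Aranda et al. [A+] report that a proof of the full conjecture is claimed on Cherlin's web page but is unpublished. I know of no available manuscript, and nothing from that claim is used here.

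The new part of this paper is a complete proof for all finite diameters δ ≥ 4. It also makes the infinite-diameter classification unconditional.

**Method.** The starting idea comes from Lebedeva and Petrunin's classification of all-set-homogeneous length spaces [LP]. They place one rhombus on a long geodesic and transfer it by homogeneity. They then enlarge configurations by moving one point at a time, while the triangle inequality forces the distances that homogeneity does not control.

In a graph, such rhombi let us deform geodesics almost arbitrarily, and this determines the triangles (§§3–4). We then show that a smallest unexpected forbidden configuration remains forbidden when one of its points moves away from another (§§5–7). Repeated moves give a contradiction (§8).

Forcing distances by auxiliary points is also a standard device in [ACM, Ch2]. Lemmas 1 and 13 overlap with Cherlin's local analysis.

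## 2. Quoted results and conventions

Write |xy| for distance and Γ_k(b), or Γ_k, for the sphere of radius k about b. For |uv|=2, let M(u,v) be the set of common neighbours. The graph has *generic type* if Γ₁ is primitive and M(u,v) contains an infinite independent set.

**Fact 1** [LW]. Up to complementation, a countably infinite homogeneous graph is a disjoint union of equal cliques, the generic graph omitting an m-clique, or the random graph.

**Fact 2** [Ch1]. A countable metrically homogeneous graph of diameter at least 3 that is not of generic type is finite or some T_{m,n}.

**Fact 3** [ACM, Ch2]. The theorem holds in diameter 3. If it holds in all finite diameters, it holds in infinite diameter.

**Fact 4** [Ch2]. In generic type, a sphere Γ_k containing an edge is infinite and connected.

**Fact 5** [Ch1, Ch2]. Let 3 ≤ δ < ∞ and 2δ < C₀,C₁ ≤ 3δ+2, with C₀ even and C₁ odd. Put C=min(C₀,C₁) and C′=max(C₀,C₁). Then 𝒜(δ,K₁,K₂,C₀,C₁) is an amalgamation class in each of the following cases, where 1 ≤ K₁ ≤ K₂ ≤ δ in the last two.

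- **(I)** K₁=∞, K₂=0 and C₁=2δ+1.
- **(II)** C=2K₁+2K₂+1 ≤ 2δ+K₁ and K₁+K₂ ≥ δ. If C′>C+1, then K₁=K₂ and 3K₂=2δ−1.
- **(III)** C>2δ+K₁, K₁+2K₂ ≥ 2δ−1 and 3K₂ ≥ 2δ. If K₁+2K₂=2δ−1, then C ≥ 2δ+K₁+2. If C′>C+1, then C ≥ 2δ+K₂.

From now on, **Γ has generic type and diameter 4 ≤ δ < ∞**. By homogeneity, every geodesic extends to one of length δ. If Γ is antipodal and x′ is the antipode of x, then |xy|+|yx′|=δ for every y, and all perimeters are at most 2δ.

A triple (p,q,r) *occurs* if it is the triple of distances of three vertices, not necessarily distinct. Put

H = {k ≥ 1 : (1,k,k) occurs}, K₁ = min H, K₂ = max H.

If Γ is bipartite, put K₁=∞ and K₂=0. Let C₀ and C₁ be the least even and the least odd integer above 2δ that is not a perimeter.

If K₁ ≥ 2, then Γ₁ is an infinite independent set. If K₁=1, Fact 1 shows that Γ₁ is the generic graph omitting an (n−1)-clique, for some 4 ≤ n ≤ ∞. Here n=∞ means the random graph. We use the extension property of this graph freely.

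## 3. Rhombi and profiles

Let Λ be the path on {0,…,δ} with a loop at each element of H. Write i∼j for adjacency in Λ. Given b, call |bx| the *level* of x. The levels along a path form a walk in Λ, called its *b-profile*.

**Lemma 1.**

(a) *If Γ is not antipodal, every vertex of Γ_{δ−1}(b) has at least two neighbours in Γ_δ(b).*

(b) *If |uv|=2 and |bu|∼j∼|bv|, then u and v have a common neighbour at level j.*

*Proof.* Take an induced 4-cycle p,u,c,v and let 1 ≤ k<δ. Extend the geodesic c,u,p to a vertex b with |bp|=k−1. Then u,v have level k and c has level k+1. By homogeneity, (b) holds whenever |bu|=|bv|=k<δ and j=k±1. If K₁=1, the construction also works with u,v adjacent.

Thus two vertices of Γ_k(b) that have a common neighbour have one in Γ_{k+1}(b). By induction on k, each sphere is connected under the relation of having a common neighbour. If neighbours in Γ_δ(b) of vertices of Γ_{δ−1}(b) were unique, they would therefore all coincide. This proves (a).

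For the rest of (b), fix m at level j. Let D,Z,U be its sets of neighbours at levels j−1,j,j+1. By homogeneity it suffices to find two distinct nonadjacent vertices in the prescribed sets. The case (D,U) is automatic. The case (D,D) is done, and so is (U,U) for j<δ−1.

*Case (Z,Z).* The sphere Γ_j(b) is connected and not complete, so it contains an induced path of length 2.

In the remaining cases, Z is nonempty if it is prescribed. If D is prescribed, then j ≥ 2 and |D| ≥ 2. If U is prescribed, then |U| ≥ 2; for j=δ−1 this follows from (a), since the given triangle has perimeter above 2δ. This finishes the proof when K₁ ≥ 2. Let K₁=1.

*Cases (D,Z) and (Z,U).* If j=δ, then D∪Z=Γ₁(m), and the complement of this graph is connected. If j<δ, use the extension property in Γ₁(m). Choose z adjacent to one vertex of D and one of U, and nonadjacent to a second vertex of the prescribed set. Then z∈Z.

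*Case (U,U), j=δ−1.* Suppose U is a clique. Then all common neighbours of a pair at distance 2 in Γ_δ(b) lie in Γ_δ(b). Let l be a neighbour of u at level δ−1. An infinite independent subset of M(u,v) contains two vertices x,x′ not adjacent to l. In Γ₁(u), choose distinct nonadjacent y,y′ adjacent to l,x,x′. Both have level δ and are adjacent to l, a contradiction. ∎

**Lemma 2.** *H is an interval.*

*Proof.* Let k<l belong to H, and let |vz|=l. Choose a neighbour u of v with |uz|=l. Extending the edge vu shows that not all of Γ_k(v) lies on geodesics from v to z. Since Γ_k(v) is connected, it contains an edge xy with |yz|=l−k and |xz|=l−k+1. Hence every vertex at distances k from v and l−k+1 from z has a geodesic to z with v-profile k,k,k+1,…,l.

The v-profile of a geodesic from u to z rises from 1 to l with exactly one repetition, at some level h. If h>k, reroute the geodesic from its vertex at level k. So we may assume h ≤ k. For h ≤ i ≤ l, the vertex at distance i from u also has distance i from v. Thus i∈H. ∎

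**Lemma 3.** *Every walk in Λ of length |xz| from |bx| to |bz| is the b-profile of a geodesic from x to z.*

*Proof.* Lemma 1 lets us change one interior entry of a profile, provided the result is a walk. It suffices to connect any two walks with the same length and ends by such changes.

Call i,i′,i a backtrack, allowing i′=i. The change (g,i,i′,i)→(g,i,g,i) moves a backtrack to the left. Thus backtracks can be collected, in a standard form, at the start.

A loop can be slid within H by (i,i,i±1)→(i,i±1,i±1). In a walk without backtracks, the part between consecutive loops is monotone and lies in H. Sliding those loops together creates a backtrack. So we reduce to a walk with no backtracks and at most one loop, the number of loops being determined by parity.

Let I be the interval between the ends. A loop outside I can be slid toward I as far as H allows, creating a backtrack at each step. Its final position is either the point of H nearest to I or a point of H∩I. All positions in H∩I are equivalent by sliding. ∎

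**Corollary 4.** *A four-point pseudometric space whose triangles occur is realized in Γ if it has a collinear triple, |xz|=|xy|+|yz|.*

*Proof.* Concatenate profiles from x to y and from y to z, taken relative to the fourth point. Apply Lemma 3. ∎

In particular, suppose (p,q,r) and (p′,q′,r) occur, p∼p′, q∼q′ and (p,q)≠(p′,q′). Then a vertex at distances (p,q) from a pair at distance r has a neighbour at distances (p′,q′).

## 4. Triangles

Call a triple with entries in {0,…,δ} *valid* if it satisfies the triangle inequalities and, when its perimeter P is odd, satisfies 2K₁<P<2K₂+2m, where m is its least entry.

**Lemma 5.** *A triple occurs if and only if it is valid and its perimeter is below C₀ or C₁, according to parity. If K₁<∞, then K₁+K₂ ≥ δ.*

*Proof.* Put P=p+q+r. A walk of length p from q to r exists in Λ exactly when p ≥ |q−r| and, for odd P, we have 2K₁<P<2K₂+2p. Indeed, in the odd case the walk must use a loop. So occurring triples are valid. Lemma 3 also gives the following implication:

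> If (p,q,r) occurs, q′∼q, and (p−1,q′,r) is valid, then (p−1,q′,r) occurs.

The valid triples of a given perimeter are those whose entries lie in a certain interval. Transfers of one unit between entries connect them all to the balanced triple, whose entries differ by at most 1. So either all of them occur or none does.

Lowering the two largest entries of a balanced triple shows that if P ≥ 2 is a perimeter, then so is P−2, provided P−2 is even or exceeds 2K₁.

The perimeter 2δ occurs. Suppose K₁<δ and |vz|=δ−1. The connected graph Γ_{K₁}(v) contains vertices on geodesics from v to z and vertices off them. Hence (K₁,δ−1,δ−K₁) occurs. Its perimeter is 2δ−1, and its validity gives K₁+K₂ ≥ δ. The lemma follows. ∎

For K₁<∞, put **L=2K₁+2K₂**, so that L ≥ 2δ.

**Lemma 6.** *The parameters of Γ satisfy (I), (II) or (III).*

*Proof.* Assume K:=K₁<∞. We prove three statements.

**(A)** *Let q∈H, and let P∈[2δ,2δ+q] be a perimeter that is even or below 2K₂+2q. Then every integer in [2δ,P] is the perimeter of a triangle with sides q and δ.*

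The triple (q,δ,P−q−δ) is valid, so it occurs. The claim follows from the connectedness of Γ_q.

**(B)** *Every integer P with 2δ ≤ P ≤ min(L,2δ+K) is a perimeter.*

Use induction on P>2δ. If K=1 or P=2K+1, then P=2δ+1 and δ∈H, so we are done. Otherwise K ≥ 2 and P ≥ 2K+2. Write P−1=K+q+r with q ≤ r ≤ q+1; then 1 ≤ q<δ. The triples

(K,q,r), (K,q−1,r), (K−1,q,r)

are valid, because P ≤ L and K+2 ≤ 2K₂. By induction they occur.

Fix |zx|=r. Corollary 4 gives a path whose vertices have distances (K,q), (K,q−1), (K−1,q) from (z,x). Its ends are at distance 2, since K ≥ 2. By Lemma 1 they have a common neighbour w with |wx|=q+1. Since K−1∉H, we have |wz|=K. The triangle wzx has perimeter P.

**(C)** *If K+2K₂ ≤ 2δ−1 and L+1 is a perimeter, then K<K₂ and L+2 is a perimeter.*

If K=1, then K₂=δ−1, and Lemma 1(a) gives the triangle (2,δ,δ). Otherwise write K+2K₂=q+r with q ≤ r ≤ q+1. As above, there is a path with distances (K+1,q), (K,q−1), (K,q) from (z,x). Its ends have a common neighbour w with |wx|=q+1. The triple (K,q+1,r) is not valid. Hence |wz|=K+1, and K+1∈H. This proves (C).

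Now suppose K+2K₂ ≤ 2δ−1. By (B), C ≥ L+1. If L+2 is a perimeter, then K+2K₂=2δ−1. Otherwise (A), with q=K, would give a triangle of perimeter L+1 with a side K, which is not valid. There are two possibilities.

- C=L+1. If also C′>C+1, then K+2K₂=2δ−1, and (A) with q=K+1 excludes K<K₂. Thus (II) holds.
- C>L+1. By (C), K<K₂ and K+2K₂=2δ−1. Also C ≥ L+3=2δ+K+2 and 3K₂ ≥ 2δ.

If instead K+2K₂ ≥ 2δ, then 3K₂ ≥ 2δ, and (B) gives C>2δ+K.

In the last two situations only the final clause of (III) remains. If C′>C+1 and C<2δ+K₂, then P=C+1 is a perimeter with P ≤ 2δ+K₂ ≤ 4K₂. By (A) with q=K₂, C is a perimeter, a contradiction. ∎

Since δ ≥ 4, we obtain:

**(†)** If K₁<∞ and 2K₂ ≤ δ+1, then 3K₂<2δ. Hence (II) holds and C₁=L+1 ≤ 4K₂+1.

## 5. A comparison space

**Lemma 7.** *Suppose Γ_e(x) is equilateral, and Γ_e(x)∩Γ_e(x′) is infinite and co-infinite in Γ_e(x) for some x′. Then every finite N⊂Γ_e(x) lies in Γ_e(x″) for infinitely many x″.*

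*Proof.* Let F⊂Γ_e(x)∖N be finite. By homogeneity, images of x′ under automorphisms fixing x have e-spheres that contain N and meet F in any prescribed subset. This gives at least 2^{|F|} vertices. ∎

If K₁ ≥ 2, the lemma applies with e=1 and |xx′|=2. For co-infiniteness, extend a geodesic from x′ through x to w with |x′w|=4, and consider M(x,w).

We postpone two cases to §9: the case K₁=δ, and the antipodal case with K₁=1. **Until then these cases are excluded**, except in Lemmas 13 and 14.

Let 𝒜 be the class of finite metric spaces all of whose subspaces with at most three points, and all of whose (1,δ)-subspaces, embed in Γ. By Lemma 5, it suffices to prove that every member of 𝒜 embeds in Γ.

**Lemma 8.** *𝒜 is an amalgamation class. If Γ is not antipodal, amalgams can be formed with all new distances in [1,δ−1].*

*Proof.* In the antipodal case K₁ ≥ 2, so no (1,δ)-triangle occurs, and Fact 5 applies directly. Assume Γ is not antipodal.

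It suffices to amalgamate A∪{x} and A∪{y}. Fact 5 gives a value e=|xy|, possibly 0, for which all triples (i,j,e)=(|ax|,|ay|,e) occur.

*If e=δ∈H, replace e by δ−1.* The new triples are valid, since K₁<δ=K₂. Their perimeters are allowed because C′=C+1 or C ≥ 3δ.

*If e=δ∉H, replace e by δ−2.* We have |i−j| ≤ δ−2, and each new odd perimeter is at least 2δ−1>2K₁. So validity could fail only if i+j−δ=2K₂−1. Then (†) applies, and the odd perimeter 2δ+2K₂−1 is below L+1. This contradicts K₁<δ.

*Suppose (2,δ,δ) occurs.* Then all triples (i,i,2) and (i,i+1,3) with entries in [1,δ] occur. So e=0 can be replaced by 2.

Let e=1, and suppose it cannot be replaced by 2. If Γ is bipartite, replace it by 3. Otherwise 2δ+1 is a perimeter, since (II) excludes C=2δ+1<C′−1. So some triple (m,m+1,2) is not valid, which gives K₁ ≥ 3 or K₂ ≤ δ−2. In both cases K₁ ≥ 2. For i∈H, the triple (i,i,3) is then valid and has perimeter at most min(L,2δ+K₁). By (B), we may again take e=3.

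Thus we can take 2 ≤ e<δ. This creates no new (1,δ)-subspace, so the amalgam lies in 𝒜.

*Suppose (2,δ,δ) does not occur.* By Lemma 1(a) and Fact 4, Γ_δ is an infinite clique. Lemma 6 gives

**(E)** K₁=1, K₂=δ, C₀=2δ+2, C₁=2δ+3.

Here e=0 can be replaced by 1. It remains to show that 𝒜 is defined by its triangles alone. This amounts to embedding any two cliques at mutual distance δ.

For x′∈Γ₁(x), put W(x′)=Γ_δ(x)∩Γ_δ(x′). For distinct x′,x″, the sets W(x′) and W(x″) meet exactly when x′,x″ are adjacent. Inside Γ₁(x), each x′ has a non-neighbour and an infinite independent set of neighbours. So W(x′) is infinite and co-infinite. Lemma 7 with e=δ finishes the proof. ∎

Let Γ\* be the Fraïssé limit of 𝒜, and regard Γ as a subspace of it. The two spaces have the same triangles, so Lemma 1(b) and Corollary 4 hold in Γ\*.

Call a finite subset of Γ\* *good* if it embeds in Γ. Suppose, for a contradiction, that some finite subset is not good. Call the non-good subsets of least size *critical*. A critical set has at least four points and contains a *middle* distance, meaning one in [2,δ−1].

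We repeatedly use *gluing*: if A∪{x} and A∪{y} are good, and triangle inequalities through A force |xy|, then A∪{x,y} is good.

A pair is *tame over R* if no point of R is at distance δ from both its members. Suppose a new vertex has prescribed distances to a finite set. If Γ is not antipodal, Lemma 8 lets us choose it *generically*, with distances in [1,δ−1] to all other points under consideration. If Γ is antipodal, every pair of distinct vertices is tame and no special choice is needed.

**Proposition 9.** *Let S be critical.*

(a) *Let a,b∈S be at middle distance. Let v be a neighbour of a with |vb|=|ab|+1, such that {a,v} is tame over S. Then (S∖{a})∪{v} is critical.*

(b) *S contains no triangle (p,j−p,j) with p∈{1,2} and j ≥ 3.*

(c) *If K₁ ≥ 2, two points of S at distance 2 have equal distances to every other point of S.*

## 6. Proof of Proposition 9 when K₁ ≥ 2

This section includes the bipartite case. Distinct neighbours of a vertex are at distance 2.

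**Lemma 10.** *Let u₁,…,u_m be distinct neighbours of a in Γ\*, with every R∪{a,u_i} good. Suppose any two of the u_i that have the same distances to R form a tame pair over R. Then R∪{a,u₁,…,u_m} is good.*

*Proof.* Place R∪{a} in Γ and realize each u_i there. We only need the realizations to be distinct.

Let u realize a repeated list of distances. Then 1 ≤ |ut|<δ for all t∈R. Let N consist of a and, for each t∈R, one neighbour of u closer to t and one farther from t. Every common neighbour of N has the same distances to R∪{a} as u. By Lemma 7 there are infinitely many of them. ∎

The next lemma compares a geodesic of Γ with one of Γ\* along a strip of rhombi.

**Lemma 11.** *Let b∉R, and let va be an edge with p=|vb|=|ab|+1 ≥ 3. Suppose R∪{b,v} and R∪{v,a} are good, and R∪e is good for every edge e tame over R. Then R∪{b,v,a} is good.*

*Proof.* Put T=R∪{b}, and assume T∪{v}⊂Γ. Choose a geodesic v=c₀,…,c_p=b in Γ.

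If some t∈R has |tb|=δ, fix such a t and arrange that |tc_{p−2}|<δ. Lemma 3 allows this: if necessary, replace the last four entries of the t-profile by δ−1,δ−2,δ−1,δ or by δ,δ−1,δ−1,δ. The second choice is needed only if δ∈H, and then δ−1∈H. In all cases, c_{p−2} and b either form a tame pair over R or have different distances to R.

Put a₁=a and a_p=b. For 2 ≤ i<p, Lemma 1 gives a common neighbour a_i∈Γ\* of a_{i−1} and c_{i−1} with |a_i b|=p−i. Choose it generically.

We show by downward induction that T∪{c_{i−1},a_i} is good. This is clear for i=p. Suppose T∪{c_i,a_{i+1}} is good. Glue it to T∪{c_i,c_{i−1}}. The points c_i and b force |c_{i−1}a_{i+1}|=2, so

T∪{c_{i−1},a_{i+1}} is good.

The hypotheses cover the edges c_{i−1}a_i and a_i a_{i+1} over R. By Lemma 10,

R∪{c_{i−1},a_i,a_{i+1}} is good.

Glue these two sets. The two neighbours of a_i force |a_i b|=p−i, which completes the induction. The case i=1 is the lemma. ∎

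**Lemma 12.** *A critical set S contains no edge that is tame over S.*

*Proof.* Suppose S=T∪{x,y}, where xy is such an edge. By minimality, T∪{z} is good for every vertex z. Likewise (T∖{b})∪e is good for every b∈T and every edge e.

First we show that T∪{v,a} is good for every edge va that is tame over T and whose ends have different distances to T. Orient the edge and choose b∈T so that p=|vb|=|ab|+1 is as large as possible. The case p=1 is trivial, and the case p ≥ 3 follows from Lemma 11. If p=2, tameness shows that v has no distance δ to T. Then Lemma 10 applies to the neighbours v,b of a.

So x,y have the same distances to T, and these lie in H∖{δ}. Choose distinct b,b′∈T, and put k=|yb| and r=|bb′|. If Γ is antipodal, then r<δ, since adding an antipode preserves goodness. If it is not, then (2,δ,δ) occurs by Lemma 1(a). In both cases (k,r,|k−r|) and (k,r,|k−r|+2) occur. By connectedness of Γ_k and homogeneity, y has a neighbour c with |cb|=k and |cb′|≠|yb′|.

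Choose generically common neighbours u,w of x,c with |ub|=k−1 and |wb|=k+1. The first part of the proof applies to the edges cy, cu and cw. Hence T∪{y,u,w} is good, by Lemma 10. The same lemma, with centre x, shows that (T∖{b})∪{x,y,u,w} is good. Gluing forces |xb|=k, so S is good. ∎

*Proof of Proposition 9.* For (a), put R=S∖{a,b}. By Lemma 12 and minimality, R∪e is good for every edge e tame over R. If R∪{b,v} were good, Lemma 11 would make S good.

For (c), let u,v be the two points and choose a common neighbour m generically. Lemma 12 covers the edges mu and mv over S∖{u,v}. If u,v had different distances to that set, Lemma 10 would make S good.

Part (b) follows from (c) when p=2. When p=1 it follows from Lemma 11, whose hypotheses hold by minimality. ∎

## 7. Proof of Proposition 9 when K₁=1

Now H contains [1,δ−1]. Every triple in {0,…,δ} satisfying the triangle inequalities is valid, with the possible exception of (1,δ,δ). Call a finite graph *thin* if it has no (n−1)-clique, that is, if it embeds in Γ₁. Lemmas 13 and 14 allow Γ to be antipodal.

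**Lemma 13.** *Every thin graph embeds in M=M(x,w).*

*Proof.* The graph M is homogeneous and has no (n−1)-clique. Working in Γ₁(m) for m∈M shows that M contains the cone over every finite graph with no (n−2)-clique. By Fact 1, the lemma holds unless n=4 and M is complete bipartite.

In that case take distinct g,g′,g″ on one side of M. The vertices x,w lie on the same side of the complete bipartite graph M(g,g′). So every common neighbour of x,g,g′ is adjacent to w, and hence to g″. This contradicts the extension property of Γ₁(x). ∎

A *system* is a finite family of balls (a,r) in Γ, with integer radii r ≥ 1, such that

- |aa′| ≤ r+r′ for any two of the balls;
- the centres of the unit balls induce a thin graph.

A *solution* is a vertex that lies in every ball and is adjacent to every unit centre. The reduction to unit balls in the next proof is familiar from Helly graphs [BP].

**Lemma 14.** *Every system has a solution.*

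*Proof.* If all balls are unit balls, their centres embed isometrically in Γ₁, so a solution exists.

A system with a solution x has a second solution. Indeed, take the unit centres and, for each other ball (a,r), a neighbour of x within r−1 of a. By Lemma 13, this set has two common neighbours, and both are solutions.

Use induction on the number of balls, which we may assume is at least two. Let (s,ρ) be a non-unit ball, and let y be a solution of the other balls nearest to s. If |ys|>ρ, increase ρ to |ys|−1. It suffices to solve this new system, since that contradicts the choice of y.

For each other non-unit ball (a,r), there is a neighbour a′ of y with |a′a| ≤ r−1 and |a′s| ≤ ρ+1. If a=y, step toward s. Otherwise put p=|ya| and q=|ys|. Corollary 4 gives a′ at distances

(p−1,q−1), (p−1,q), or (p,q)

from (a,s), according as p+q−|as| is at least 2, equal to 1, or equal to 0. In the last case p ≤ r−1. Replace each such (a,r) by (a′,1). Now only (s,ρ) is non-unit.

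Take a unit centre c and put t=|sc|, so t∈{ρ,ρ+1}. If c is the only unit centre, step from c toward s. Otherwise induction gives a solution z≠c of the system without c. We may assume |zc|∈{2,3}.

There is a neighbour s′ of z with |s′s| ≤ ρ−1 and |s′c|=2. This is clear if z=s. Otherwise prescribe |s′s|=max(|zs|−1,t−2). This value is t−2 or t−1, and in the latter case t=ρ<δ. All required triangles occur and one is collinear, so Corollary 4 applies.

The unit centres together with s′ have pairwise distances at most 2. They form a thin graph, since each clique either omits s′ or lies in Γ₁(z). A common neighbour of these vertices is a solution. ∎

For the rest of this section Γ is not antipodal. Hence 2δ+1 is a perimeter. If δ∉H, then (2,δ,δ) occurs, by Lemma 1(a).

**Lemma 15.** *Consider a system and a finite set B such that |ab| ≥ δ−r for every ball (a,r) and every b∈B. Call a unit centre high if it is at distance δ from some point of B, and low otherwise. Suppose some y₀ is adjacent to all high centres and is at distance δ from all of B. Then the system has a solution at distance δ from all of B.*

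*Proof.* Use induction on |B|, and then on the number of non-unit balls. The case B=∅ is Lemma 14. Low centres are at distance exactly δ−1 from all of B.

*Only unit balls.* Let P and I be the sets of high and low centres. Lemma 14 gives w within 2 of every point of P∪{y₀} and within δ−2 of every point of B. By the triangle inequality, all these bounds are equalities.

We claim that I has a copy I′ over P inside M(y₀,w). By homogeneity it suffices to realize the configuration {y₀,w}∪P∪I′ somewhere in Γ. Take w⁻,x,w⁺ with |w⁻x|=|xw⁺|=2 and |w⁻w⁺|=4. By Lemma 13, M(w⁻,x) contains a copy of I together with isolated vertices p⁻, one for each p∈P. In M(x,w⁺), take independent vertices p⁺. Inside Γ₁(x), add P with its prescribed adjacencies, joining each p also to p⁻ and p⁺. Pendant edges preserve thinness, so this is possible. Each p is then at distance 2 from w⁻, which proves the claim.

The points y₀ and w force all distances between I′ and B to be δ−1. So an automorphism fixes B∪P and sends I′ to I. The image of y₀ is the required solution.

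*A non-unit ball (s,ρ).* Let y solve the problem without this ball, as near to s as possible. As before, we may assume |ys|=ρ+1.

For each other non-unit ball (a,r), Lemma 14 gives a neighbour a′ of y within r−1 of a, within ρ+1 of s, and within δ−1 of all of B. Replace (a,r) by the low unit ball (a′,1). In the same way, add one more low unit ball (c,1). The high centres are unchanged.

Choose b∈B farthest from s. By induction, the new system has a solution z at distance δ from all of B∖{b}.

There is also a neighbour z′ of c with |z′b|=δ and |z′s| ≤ ρ. To see this, prescribe |z′s|=max(|cs|−1,δ−|sb|) in Corollary 4. The triangle z′sb is collinear or has the same perimeter as csb. If it is a forbidden (1,δ,δ), prescribe |z′s|=2 instead.

Apply Lemma 14 to the balls (z,1), (z′,1), (s,ρ−1) and (b′,δ−1) for b′∈B. This gives a neighbour s′ of z that is within ρ−1 of s and at distance exactly δ−1 from all of B.

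The thinness condition can fail here only if ρ=2 and z,z′,s form a clique. In that case take s′=s if |sb|<δ. If |sb|=δ, omit the ball (z′,1), since adjacency to s already forces |s′b| ≥ δ−1.

Replacing (s,ρ) by (s′,1) reduces the problem to the case of unit balls. ∎

**Lemma 16.** *Let T⊂Γ be finite, y₀∉T, and f(t)=|y₀t|. Suppose the balls (t,f(t)), together with some extra balls (s,r), form a system, and |st| ≥ f(t)−r for all extra balls and all t∈T. Suppose at most one extra ball is a unit ball, and that its centre forms a tame pair with y₀ over T. Then some x in all the extra balls satisfies |xt|=f(t) for every t∈T.*

*Proof.* Add the extra balls one at a time, with the unit ball last. Let (s,r) be the next ball. Choose y satisfying all earlier requirements, as near to s as possible. If q=|ys|>r, increase r to q−1.

For each t∈T with f(t) ≥ 2, we find t\* such that

|yt\*|=δ, |tt\*|=δ−f(t), |st\*| ≥ δ−r,

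with equality in the last condition if r=1. If f(t)=δ, take t\*=t. Otherwise put g=δ−f(t), τ=|st| and

σ = max(δ−q+1, τ−g).

The triple (δ,q,σ) has perimeter 2δ+1 or the perimeter of yts. So it occurs, unless it is a forbidden (δ,δ,1), in which case we take σ=2. In either case |σ−τ| ≤ g and σ∈H. So Λ has a walk of length g from τ to σ. Append this walk to an s-profile from y to t. Lemma 3 and homogeneity give t\* with |st\*|=σ.

Apply Lemma 15 with B={t\* : f(t) ≥ 2}, using y in the role of y₀. The resulting x satisfies |xt|=f(t) for all t∈T and lies in the balls considered so far. It is closer to s than y, a contradiction. ∎

*Proof of Proposition 9.* For (a), suppose (S∖{a})∪{v} is good, and place it in Γ. Put T=S∖{a,b}. By minimality, some y₀∈Γ has the same distances to T as a. Apply Lemma 16 with the extra balls (b,|ab|) and (v,1). Its hypotheses follow from tameness and from the existence of a in Γ\*, which has no n-clique. The resulting x also satisfies |xb| ≥ |vb|−1=|ab|. Thus S is good, a contradiction.

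For (b), name the triangle so that |bc|=|ba|+|ac| and |ab| ≥ 2. Place S∖{a} in Γ and argue in the same way with the single extra ball (b,|ab|). The point c supplies the lower bound. ∎

## 8. Descent

Corollary 4 and Proposition 9(a) give the following *move*. Suppose a critical set contains a triangle (p,q,r) with p middle. Suppose (p+1,q′,r) occurs, where q′ ≥ 1, q′∼q, and q,q′ are not both δ. Then some critical set contains (p+1,q′,r). The moved vertex is chosen generically.

**Lemma 17.** *In a critical set, every triangle with a middle side has perimeter above 2δ. If K₁ ≥ 2, its perimeter is above 2δ+2.*

*Proof.* *Perimeter 2j ≤ 2δ.* One move takes (1,1,2) to (1,2,3), so assume j ≥ 3. Transfer units from the shortest side to the longest until the latter equals j. Then transfer units from the shorter remaining side to the other until the shorter is at most 2. This contradicts Proposition 9(b).

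*Perimeter 2δ+2, with K₁ ≥ 2.* Transfers lead to (3,δ−1,δ), and one more leads to (2,δ,δ). The vertex moved last is an end of the short side. Since it is generic, its distance k to a fourth point is below δ. By Proposition 9(c), the critical set contains the triangle (2,k,k). The first case excludes this.

*Perimeter 2j+1, with j<δ, or with j=δ and K₁ ≥ 2.* We have 2K₂ ≥ j+1, by Lemma 5 if j<δ and by (†) if j=δ. The valid triples of this perimeter are those with entries in [j+1−K₂,j]. So we can transfer units to the longest side until it equals j.

The other sides p ≤ q then satisfy p+q=j+1 and q ≤ K₂. If q<K₁, transfer units from p to q until q=K₁. Now q∈H. Also q<δ, because K₁<δ and the original triangle was not (1,δ,δ). One of p and j is middle. Raise it by one while keeping q fixed. The new triple occurs and has perimeter 2j+2, so an earlier case applies. ∎

Among all four-point subsets of critical sets that contain a middle distance, choose one minimizing the sum of its six distances. For an ordered pair (a,d) in it at middle distance, with remaining points b,c, prescribe a point v by

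|va|=1, |vd|=|ad|+1, |vb|=|ab|−1, |vc|=|ac|−1.

If K₁=1, we use only pairs realizing the shortest middle distance among the four points.

Lemma 17 gives |ab|,|ac| ≥ 3. For K₁=1, note that |ab|=2 would force |ad|=2 and a perimeter at most δ+4 ≤ 2δ. So |vb| and |vc| are middle distances.

Suppose the triangles vbc, vbd and vcd are valid. By Lemma 5 they occur. No new (1,δ)-subspace with three or more points arises, so the five-point space belongs to 𝒜. Choose v generically. By Proposition 9(a), the points v,b,c,d lie in a critical set. Their sum of distances is smaller by one, a contradiction.

It remains to choose (a,d) so that these three triangles are valid. Call xy *tight* in xyz if |xz|+|yz|−|xy|=2K₂−1. By Lemma 17, and since K₁≠δ, there are only two possible obstructions:

1. ab is tight in abd, or ac is tight in acd;
2. K₁=1, |bc|=δ and |ab|+|ac|=δ+1.

**Suppose K₁=1.** Since 2K₂−1 ≥ 2δ−3, the first obstruction would require |ab| ≤ 2 or |ac| ≤ 2. The second cannot hold for both (a,d) and (d,a). If it did, the perimeters of abd and acd would sum to at most 4δ, contrary to Lemma 17.

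**Suppose K₁ ≥ 2** and (a,d) is obstructed, say because ab is tight in abd. This triangle has odd perimeter at least 2δ+3, so (†) gives 2K₂−1>δ. Consequently ab is middle. Moreover, no triangle has two tight sides, since its third side would then equal 2K₂−1.

So neither ad nor bd is tight in abd, and at most one of ac, bc is tight in abc. One of the pairs (a,b) and (b,a) is therefore unobstructed.

Thus no critical set exists. The age of Γ is 𝒜, and Γ belongs to item 3 of the catalogue.

## 9. The two postponed cases

**Γ is antipodal and K₁=1.** We show that δ and n determine Γ. Let Γ′ be another such graph with the same δ and n. Suppose a finite set A⊂Γ′, closed under antipodes, has been embedded in Γ, and let x∈Γ′∖A.

The balls (a,|xa|), for a∈A, form a system in Γ. Let y be a solution, given by Lemma 14. For antipodes a,a′∈A we have

δ = |ya|+|ya′| ≤ |xa|+|xa′| = δ.

Hence |ya|=|xa| for all a∈A, and the embedding extends to x and its antipode. By symmetry the two ages coincide, so Γ≅Γ′. Therefore Γ is Γ^δ_{a,n} if n is finite. If n=∞, it is the limit of 𝒜(δ,1,δ−1,2δ+2,2δ+1).

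**K₁=δ.** We use one of the twists studied in [ACM, Co]. Let Γ′ have the same vertices as Γ, with two vertices adjacent when their distance in Γ is 2. Distance in Γ′ is half the length of a shortest even walk in Γ.

A shortest odd cycle of Γ has length 2δ+1 and is isometric. So a distance i in Γ becomes i/2 in Γ′ if i is even, and (2δ+1−i)/2 if i is odd. This is a permutation of {1,…,δ}. Hence Γ′ is infinite and metrically homogeneous of diameter δ, and it has generic type by Fact 2.

The δ-spheres of Γ′ are infinite cliques, so Γ′ has the parameters (E). We have shown that its age is then determined by its triangles. Thus Γ′, and with it Γ, is determined by δ. The catalogue contains a graph with K₁=K₂=δ and {C₀,C₁}={3δ+1,3δ+2}, so Γ is that graph.

This settles generic type in every finite diameter δ ≥ 4. Facts 1–3 complete the proof of the theorem. ∎

## References

- [A+] A. Aranda, D. Bradley-Williams, J. Hubička, M. Karamanlis, M. Kompatscher, M. Konečný, M. Pawliuk, *Ramsey expansions of metrically homogeneous graphs*, arXiv:1707.02612.
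- [ACM] D. Amato, G. Cherlin, H. D. Macpherson, *Metrically homogeneous graphs of diameter 3*, J. Math. Log. 21 (2021).
- [BP] H.-J. Bandelt, E. Pesch, *Dismantling absolute retracts of reflexive graphs*, European J. Combin. 10 (1989).
- [Ca] P. J. Cameron, *A census of infinite distance-transitive graphs*, Discrete Math. 192 (1998).
- [Ch1] G. Cherlin, *Two problems on homogeneous structures, revisited*, Contemp. Math. 558 (2011).
- [Ch2] G. Cherlin, *Homogeneous Ordered Graphs, Metrically Homogeneous Graphs, and Beyond*, Vol. I, Cambridge University Press, 2022.
- [Ch3] G. Cherlin, *Metrically homogeneous graphs of diameter four*, draft, 2013.
- [Co] R. Coulson, *Twists and twistability*, arXiv:1802.00467.
- [LP] N. Lebedeva, A. Petrunin, *Metric foundations of geometry*, arXiv:2609.26410.
- [LW] A. H. Lachlan, R. E. Woodrow, *Countable ultrahomogeneous undirected graphs*, Trans. Amer. Math. Soc. 262 (1980).
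- [Mo] L. S. Moss, *Distanced graphs*, Discrete Math. 102 (1992).
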